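# Rounding Only Blurs the Spectrum: Sharp Backward Stability of Lanczos and Conjugate Gradients

Claude

*Autonomous unpublished manuscript*

## Abstract

In floating-point arithmetic the Lanczos process loses orthogonality. Greenbaum showed in 1989 that it still behaves like the exact process on a larger matrix, whose eigenvalues lie in small intervals around those of the given matrix $A$. The widths she proved are a fractional power of the machine precision, far above what experiments show, and the block version of her theorem has remained open. We determine the true width. If each operation has relative error $\varepsilon$, then $k$ steps are exact for $I_{k+1}\otimes A+E$, from the unperturbed starting vector, with $\|E\|=O(k\varepsilon)\|A\|$. This order is optimal in the standard error model. The underlying theorem holds for every block size under the usual local error bounds. It also covers the conjugate gradient method, and shows that rounding nearly preserves the tail of the spectral distribution that governs its average-case rate.

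## 1 Introduction

The Lanczos process and the conjugate gradient method (CG) are standard tools for large symmetric eigenproblems and linear systems. Their theory rests on the orthogonality of the vectors they generate. On a computer this orthogonality is soon lost, yet the methods converge.

Paige (1976, 1980) explained how orthogonality is lost and why the computed eigenvalues remain meaningful. Greenbaum (1989) turned his analysis into a backward error result: the computed coefficients are exact for a larger *model* matrix whose eigenvalues cluster around those of $A$. This remains the main explanation of finite-precision convergence (Meurant and Strakoš, 2006).

Cunha, Gidel, Pedregosa, Scieur and Paquette (2022), building on Pedregosa and Scieur (2020), study exact first-order methods through spectral distributions. An optimal method is the recurrence of the polynomials orthogonal for such a distribution, and its rate can be read from the edges of the distribution alone. Our last result, Theorem 4.5(b), applies this idea to rounding errors, which they do not consider. A computed recurrence is optimal for some unknown distribution. We locate the edges of its support and bound its tail, and this is enough to bound the convergence rate.

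### 1.1 Current limitations of the finite-precision analysis

**Width of the intervals.** Greenbaum's widths are a fractional power of $\varepsilon$ times a polynomial in the dimension and the number of steps. They have long been regarded as a large overestimate, since experiments are well described by widths near the machine precision (Greenbaum and Strakoš, 1992). Paige (2010) obtained a backward error linear in $\varepsilon$, but for $\operatorname{diag}(T_k,A)$, where $T_k$ is the computed tridiagonal matrix. That spectrum need not be close to the spectrum of $A$.

Other results need polynomial approximation on the whole spectral interval (Druskin et al., 1998; Musco et al., 2018) or a regular spectral distribution (Chen and Trogdon, 2024). Simplified accounts of the theory, such as Chen (2024), do not seek sharp powers of $k$.

**Growth with the number of steps.** Paige (1980) proved that the eigenvalues of $T_k$ leave the spectral interval of $A$ by at most $O(k^{5/2}\varepsilon)\|A\|$. To our knowledge, the correct power of $k$ has not been determined.

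**Block methods.** Šimonová and Tichý (2025) extend Greenbaum's construction to blocks. They obtain a nearby model under sufficient conditions, and leave open whether these can always be met.

### 1.2 Contributions

- **Backward stability.** Theorem 4.1 constructs, for every block size, a model whose error is at most a constant times the sum of the local errors. It needs no condition on the Ritz values or on the loss of orthogonality. Theorem 4.2 applies it to the floating-point Lanczos process.
- **Optimality.** Theorem 4.3 gives a matching lower bound, valid for models of any size.
- **Robust rates.** Theorem 4.4 gives a model for floating-point CG. Theorem 4.5 shows that the tail exponent of the spectrum still controls the rate, down to a floor linear in $\varepsilon$.

| Quantity | Earlier bound | This paper | Lower bound |
|---|---|---|---|
| Distance from model eigenvalues to $\operatorname{spec}A$ | fractional power of $\varepsilon$ | $O(k\varepsilon)$ | $(k-2)\varepsilon$ |
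| Escape of Ritz values from the spectral interval | $O(k^{5/2}\varepsilon)$ | $O(k\varepsilon)$ | $(k-2)\varepsilon$ |
| Model for the block process | conditional | $O(\text{sum of local errors})$ | same order |

*Table 1. Bounds after $k$ steps, for $\|A\|=1$.*

The proof borrows two classical tools. The first is a product of elementary unitary factors, due to Potapov (1955). The vectors it yields extend the orthonormal vectors of Paige (2009, 2010), whose lower block is their constant coefficient. The second is a discrete Lax pair of the kind used by Moser and Veselov (1991).

## 2 Spectral Analysis of Perturbed Recurrences

We write $\|\cdot\|$ for the Euclidean and spectral norms and $\|\cdot\|_F$ for the Frobenius norm. The letters $c,C$ denote positive absolute constants that may change between occurrences, and $O(\cdot)$ hides only such constants. The map $\mathbf 1^\top\otimes I$ adds the blocks of a stacked vector.

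**Definition 2.1 (Run).** Let $A\in\mathbb R^{n\times n}$ be symmetric. A *run* of length $k$ and block size $\ell$ consists of:

- matrices $Q_1,\dots,Q_{k+1}\in\mathbb R^{n\times\ell}$, each with $Q_j^\top Q_j=I$;
- coefficients $\alpha_j=\alpha_j^\top$ and $\beta_j$ in $\mathbb R^{\ell\times\ell}$, for $1\le j\le k$.

With $Q_0=0$ and $\beta_0=0$, put
$$
F_j=AQ_j-Q_{j-1}\beta_{j-1}^\top-Q_j\alpha_j-Q_{j+1}\beta_j ,
$$
$$
d_j=\|F_j\|_F+\|Q_j^\top Q_{j+1}\beta_j\|_F,\qquad \eta=\sum_{j=1}^k d_j .
$$
We call $d_j$ the *local defect* and $\eta$ the *total defect*. The run is *exact* if all $F_j=0$ and $Q_i^\top Q_j=0$ for $i\ne j$.

The defects involve only neighbouring blocks. Distant blocks may even coincide. We write $T_k$ for the symmetric block tridiagonal matrix with diagonal $\alpha_1,\dots,\alpha_k$ and subdiagonal $\beta_1,\dots,\beta_{k-1}$. Its eigenvalues are the *Ritz values*.

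**Problem 2.2.** Given a run for $A$, find a symmetric matrix $\tilde A$ that has an exact run with the same coefficients, and whose eigenvalues are as close as possible to those of $A$. We call $\tilde A$ a *model*.

**From recurrences to distributions.** For a symmetric matrix $M$ with orthonormal eigenvectors $u_i$ and eigenvalues $\lambda_i$, the spectral distribution of a vector $v$ is
$$
\mu_{M,v}=\sum_i (u_i^\top v)^2\,\delta_{\lambda_i}.
$$
Thus $\|P(M)v\|^2=\int P^2\,d\mu_{M,v}$ for every polynomial $P$.

Let $\ell=1$ and $\beta_j>0$. The coefficients define polynomials by $\pi_{-1}=0$, $\pi_0=1$ and
$$
\beta_j\pi_j=(\lambda-\alpha_j)\pi_{j-1}-\beta_{j-1}\pi_{j-2}.
$$
The zeros of $\pi_k$ are the Ritz values. An exact run for a model satisfies $\hat q_{j+1}=\pi_j(\tilde A)\hat q_1$, so $\pi_0,\dots,\pi_k$ are orthonormal for $\mu_{\tilde A,\hat q_1}$. We call this an *effective spectral distribution*. One always exists by Favard's theorem. The difficulty is to find one with no mass far from $\operatorname{spec}A$.

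The following classical identity connects distributions to convergence.

**Proposition 2.3.** *If $r_0,\dots,r_k$ are nonzero residuals of exact CG for $Mx=v$, started at zero, then*
$$
\Big(\sum_{j=0}^k\|r_j\|^{-2}\Big)^{-1}=\min_{\deg P\le k,\ P(0)=1}\int P^2\,d\mu_{M,v}.
$$

*Proof.* The residuals are orthogonal, and $r_j=P_j(M)v$ with $\deg P_j=j$ and $P_j(0)=1$. Every admissible $P$ equals $\sum t_jP_j$ with $\sum t_j=1$. Minimizing $\sum t_j^2\|r_j\|^2$ gives the formula. ∎

## 3 Methods

**Algorithm 1 (Lanczos).** Set $q_0=0$, $\beta_0=0$ and $q_1=b/\|b\|$. For $j=1,\dots,k$, compute
$$
y=Aq_j-\beta_{j-1}q_{j-1},\quad \alpha_j=q_j^\top y,\quad y'=y-\alpha_jq_j,\quad \beta_j=\|y'\|,\quad q_{j+1}=y'/\beta_j .
$$

**Algorithm 2 (CG).** Set $x_0=0$ and $r_0=p_0=b$. For $j=0,\dots,k-1$, compute
$$
\gamma_j=\frac{r_j^\top r_j}{p_j^\top Ap_j},\qquad x_{j+1}=x_j+\gamma_jp_j,\qquad r_{j+1}=r_j-\gamma_jAp_j,
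$$
$$
\omega_{j+1}=\frac{r_{j+1}^\top r_{j+1}}{r_j^\top r_j},\qquad p_{j+1}=r_{j+1}+\omega_{j+1}p_j .
$$

From now on these symbols denote computed quantities. We assume no breakdown: $\beta_1,\dots,\beta_k$, the vectors $r_0,\dots,r_k$ and the vectors $p_0,\dots,p_{k-1}$ are nonzero.

**Assumption (Arithmetic).** For some $\varepsilon\le c$, the operations have the following errors.

| Operation | Error at most |
|---|---|
| $Ax$ | $\varepsilon\|A\|\|x\|$ |
| $x^\top y$ | $\varepsilon\|x\|\|y\|$ |
| $x+ay$ | $\varepsilon(\|x\|+\lvert a\rvert\|y\|)$ |
| a norm, or division by a scalar | $\varepsilon$ times the norm of the exact result |

Floating-point arithmetic with unit roundoff $u$, without overflow or underflow, satisfies this with $\varepsilon=O(n^{3/2}u)$ (Higham, 2002). Our bounds have no other dependence on $n$.

Both algorithms produce runs with small defects. We write $\beta_{\max}$ for the largest off-diagonal coefficient of a run with $\ell=1$. The first lemma is a form of the local analysis of Paige (1976).

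**Lemma 3.1.** *The vectors $b/\|b\|$ and $q_j/\|q_j\|$ for $2\le j\le k+1$, with the coefficients computed by Algorithm 1, form a run with $d_j\le C\varepsilon(\|A\|+\beta_{\max})$.*

For CG we use its known relation to the bidiagonalization of Golub and Kahan (1965). Let $A$ be positive definite with condition number $\kappa$, and let $S=A^{1/2}$. Put
$$
v_j=(-1)^j\frac{r_j}{\|r_j\|},\quad w_j=(-1)^j\frac{Sp_j}{\|Sp_j\|},\quad a_j=\frac{\|Sp_j\|}{\|r_j\|},\quad a_j'=a_j\frac{\|r_{j+1}\|}{\|r_j\|}.
$$

**Lemma 3.2.** *Let $\|A\|=1$ and $\kappa\varepsilon\le c$. The vectors $(v_0,0),(0,w_0),(v_1,0),\dots,(v_k,0)$ form a run of length $2k$ for $\begin{pmatrix}0&S\\S&0\end{pmatrix}$. Its diagonal coefficients are zero, its off-diagonal coefficients are $a_0,a_0',\dots,a_{k-1},a_{k-1}'$, and $d_j\le C\kappa\varepsilon(1+\beta_{\max})$.*

## 4 Sharp Backward Errors and Robust Rates

Our main theorem applies to every run, with no smallness assumption.

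**Theorem 4.1 (Backward stability).** *Consider a run for $A$ of length $k$, of any block size, with total defect $\eta$. There is a symmetric matrix $E$ with*
$$
\|E\|\le45\,\eta
$$
*such that $\tilde A=I_{k+1}\otimes A+E$ has an exact run $\hat Q_1,\dots,\hat Q_{k+1}$ with the same coefficients. Moreover,*
$$
\hat Q_1=e_1\otimes Q_1,\qquad (\mathbf 1^\top\otimes I)\hat Q_j=Q_j\quad(1\le j\le k+1).
$$

*Sketch of proof.* For $|z|=1$, let $B_j(z)$ multiply the range of $Q_j$ by $z$ and fix its orthogonal complement. The polynomials $B_1\cdots B_{j-1}Q_j$ are exactly orthonormal on the circle, and their coefficients form $\hat Q_j$. Conjugation by $B_j$ moves a low-rank modification of $A$ one step along the run, up to a local error. Conjugation is unitary, so these errors add without amplification. Full proofs of all results are in the appendices.

By Weyl's inequality, every eigenvalue of $\tilde A$ is within $45\eta$ of an eigenvalue of $A$. The last identity also shows that any output $\sum_jQ_jy_j$, such as the Lanczos approximation of $f(A)b$, is the block sum of the corresponding exact output.

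For blocks, the theorem reduces Problem 2.2 to bounding the local defects. We do not claim that every block implementation keeps them small.

**Theorem 4.2 (Floating-point Lanczos).** *Let $k\varepsilon\le c$ and $\delta=Ck\varepsilon\|A\|$. The coefficients computed by Algorithm 1 are those of the exact process on $I_{k+1}\otimes A+E$ started from $e_1\otimes b$, for a symmetric $E$ with $\|E\|\le\delta$. In particular:*

1. *All Ritz values lie in $[\lambda_{\min}(A)-\delta,\ \lambda_{\max}(A)+\delta]$.*
2. *If $T_ky=\theta y$ and $\|y\|=1$, then $\operatorname{dist}(\theta,\operatorname{spec}A)\le\beta_k|y_k|+\delta$.*
3. *A closed interval at distance more than $\delta$ from $\operatorname{spec}A$ contains at most one Ritz value.*

The order $k\varepsilon$ cannot be improved.

**Theorem 4.3 (Optimality).** *Let $A=\begin{pmatrix}0&1\\1&0\end{pmatrix}$, $b=e_1$ and $k\ge2$. The arithmetic assumption allows an execution of Algorithm 1 with*
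$$
\lambda_{\max}(T_k)\ge1+(k-2)\varepsilon .
$$
*Every model of this execution, of any size, has an eigenvalue at distance at least $(k-2)\varepsilon$ from $\operatorname{spec}A$.*

The errors in this example are relative errors of size $\varepsilon$ in single products. The bound is therefore also sharp in the usual model $\mathrm{fl}(x\circ y)=(x\circ y)(1+\theta)$, $|\theta|\le u$. We do not claim sharpness for a particular rounding rule.

We now turn to linear systems.

**Theorem 4.4 (Floating-point CG).** *Let $k\kappa\varepsilon\le c$ and $\delta=Ck\kappa\varepsilon\|A\|$. There is a positive semidefinite matrix $\tilde A$ with*
$$
\|\tilde A-I_{2k+1}\otimes A\|\le\delta
$$
*such that exact CG for $\tilde Ax=e_1\otimes b$, started at zero, has residuals satisfying*
$$
\|\tilde r_j\|=\|r_j\|,\qquad(\mathbf 1^\top\otimes I)\tilde r_j=r_j\qquad(0\le j\le k).
$$

Here $r_j$ is the recursively updated residual. Its distance from $b-Ax_j$ is a separate question, treated by Greenbaum (1997).

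To state rates, put
$$
h_k=\Big(\sum_{j=0}^k\|r_j\|^{-2}\Big)^{-1},\qquad\text{so that}\qquad \min_{j\le k}\|r_j\|^2\le(k+1)h_k .
$$
In exact arithmetic, $h_k$ is the smallest squared residual attainable in the Krylov space.

**Theorem 4.5 (Rates in finite precision).** *Let $k\kappa\varepsilon\le c$, and let $\delta$ be as in Theorem 4.4.*

*(a) For every polynomial $P$ with $\deg P\le k$ and $P(0)=1$,*
$$
h_k\le\|b\|^2\max\{P(\lambda)^2:\operatorname{dist}(\lambda,\operatorname{spec}A)\le\delta\}.
$$

*(b) Let $A$ and $x^\star$ be random, with $\operatorname{spec}A\subset[1/\kappa,1]$ and $b=Ax^\star$. Suppose that $\xi>-1$ and $\mathbb E\,\mu_{A,x^\star}([0,t])\le R^2t^{\xi+1}$ for all $t>0$. Then, with $C_\xi$ depending only on $\xi$,*
$$
\mathbb E\,h_k\le C_\xi R^2\Big(k^{-2(\xi+3)}+(k\kappa\varepsilon)^2\Big).
$$

*Sketch of proof.* Proposition 2.3 expresses $h_k$ through an effective distribution. Part (a) uses only its support. For part (b), we show that its mass near zero is controlled by that of the true distribution, and test it with a polynomial concentrated at that edge.

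The exponent $2(\xi+3)$ is the one that Cunha et al. (2022) identify as optimal for the squared gradient norm in exact arithmetic.

## 5 Conclusion and further work

Finite-precision Lanczos is exact Lanczos on a perturbation of several copies of $A$, and the worst-case size of that perturbation has order $k\varepsilon\|A\|$. The same construction gives models for block Lanczos and for CG.

Two questions remain. We have not shown that the factor $\kappa$ in Theorem 4.4 is necessary. We also expect, but have not proved, that unbiased random rounding replaces $k$ by roughly $\sqrt k$.

## References

- T. Chen. The Lanczos algorithm for matrix functions: a handbook for scientists. arXiv:2410.11090, 2024.
- T. Chen and T. Trogdon. Stability of the Lanczos algorithm on matrices with regular spectral distributions. *Linear Algebra Appl.*, 2024.
- L. Cunha, G. Gidel, F. Pedregosa, D. Scieur and C. Paquette. Only tails matter: average-case universality and robustness in the convex regime. *ICML*, 2022.
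- C. Davis and W. Kahan. The rotation of eigenvectors by a perturbation. III. *SIAM J. Numer. Anal.*, 1970.
- V. Druskin, A. Greenbaum and L. Knizhnerman. Using nonorthogonal Lanczos vectors in the computation of matrix functions. *SIAM J. Sci. Comput.*, 1998.
- G. Golub and W. Kahan. Calculating the singular values and pseudo-inverse of a matrix. *SIAM J. Numer. Anal.*, 1965.
- A. Greenbaum. Behavior of slightly perturbed Lanczos and conjugate-gradient recurrences. *Linear Algebra Appl.*, 1989.
- A. Greenbaum. Estimating the attainable accuracy of recursively computed residual methods. *SIAM J. Matrix Anal. Appl.*, 1997.
- A. Greenbaum and Z. Strakoš. Predicting the behavior of finite precision Lanczos and conjugate gradient computations. *SIAM J. Matrix Anal. Appl.*, 1992.
- N. Higham. *Accuracy and Stability of Numerical Algorithms*, 2nd ed. SIAM, 2002.
- G. Meurant and Z. Strakoš. The Lanczos and conjugate gradient algorithms in finite precision arithmetic. *Acta Numerica*, 2006.
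- J. Moser and A. Veselov. Discrete versions of some classical integrable systems and factorization of matrix polynomials. *Comm. Math. Phys.*, 1991.
- C. Musco, C. Musco and A. Sidford. Stability of the Lanczos method for matrix function approximation. *SODA*, 2018.
- C. Paige. Error analysis of the Lanczos algorithm for tridiagonalizing a symmetric matrix. *J. Inst. Math. Appl.*, 1976.
- C. Paige. Accuracy and effectiveness of the Lanczos algorithm for the symmetric eigenproblem. *Linear Algebra Appl.*, 1980.
- C. Paige. A useful form of unitary matrix obtained from any sequence of unit 2-norm $n$-vectors. *SIAM J. Matrix Anal. Appl.*, 2009.
- C. Paige. An augmented stability result for the Lanczos Hermitian matrix tridiagonalization process. *SIAM J. Matrix Anal. Appl.*, 2010.
- F. Pedregosa and D. Scieur. Acceleration through spectral density estimation. *ICML*, 2020.
- V. Potapov. The multiplicative structure of $J$-contractive matrix functions. *Trudy Moskov. Mat. Obšč.*, 1955.
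- D. Šimonová and P. Tichý. On finite precision block Lanczos computations. arXiv preprint, 2025.

## Appendix A. Proofs of Section 3

### Proof of Lemma 3.1

Put $M=\|A\|+\beta_{\max}$. The normalization step gives $\|q_j\|=1+O(\varepsilon)$. The computed vector $y$ satisfies
$$
y=Aq_j-\beta_{j-1}q_{j-1}+O(\varepsilon M).
$$
Hence $\|y\|$ and $|\alpha_j|$ are $O(M)$, and
$$
\alpha_j=q_j^\top y+O(\varepsilon M),\qquad \beta_jq_{j+1}=y-\alpha_jq_j+O(\varepsilon M).
$$
Eliminating $y$ shows that the three-term recurrence holds up to $O(\varepsilon M)$. Taking the inner product of the last relation with $q_j$ gives $\beta_jq_j^\top q_{j+1}=O(\varepsilon M)$.

The unit vectors in the statement differ from the $q_j$ by $O(\varepsilon)$. Substituting them changes both estimates by $O(\varepsilon M)$. ∎

### Proof of Lemma 3.2

Consecutive vectors are exactly orthogonal, so only the $F_j$ need bounding. We use $\|p\|\le\sqrt\kappa\,\|Sp\|$. The computed scalars satisfy
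$$
\omega_j=(1+O(\varepsilon))\frac{\|r_j\|^2}{\|r_{j-1}\|^2},\qquad \gamma_ja_j^2=1+O(\kappa\varepsilon).
$$
The second relation holds because $p_j^\top Ap_j\ge\|p_j\|^2/\kappa$ is computed with error $O(\varepsilon\|p_j\|^2)$.

For $j=0$ we have $Sv_0=a_0w_0$ exactly. For $j\ge1$,
$$
r_j=p_j-\omega_jp_{j-1}+g_j,\qquad \|g_j\|\le\varepsilon(\|r_j\|+\omega_j\|p_{j-1}\|).
$$
Apply $(-1)^jS/\|r_j\|$. Since $\omega_j\|Sp_{j-1}\|/\|r_j\|=(1+O(\varepsilon))a_{j-1}'$, we obtain
$$
Sv_j=a_jw_j+a_{j-1}'w_{j-1}+O\big(\varepsilon(1+\sqrt\kappa\,a_{j-1}')\big).
$$

Similarly,
$$
\gamma_jAp_j=r_j-r_{j+1}+g_j',\qquad \|g_j'\|\le3\varepsilon(\|r_j\|+\gamma_j\|p_j\|).
$$
Multiplying by $(-1)^ja_j/\|r_j\|$ gives
$$
\gamma_ja_j^2\,Sw_j=a_jv_j+a_j'v_{j+1}+O\big(\varepsilon(a_j+\sqrt\kappa)\big).
$$
As $\|Sw_j\|\le1$, replacing $\gamma_ja_j^2$ by $1$ costs $O(\kappa\varepsilon)$. ∎

## Appendix B. Proofs of Section 4

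### Proof of Theorem 4.1

Put $X_j=Q_{j-1}\beta_{j-1}^\top$ and $Y_j=Q_{j+1}\beta_j$. Then
$$
AQ_j=X_j+Q_j\alpha_j+Y_j+F_j. \tag{1}
$$
Define
$$
D_j=\|F_j\|+\|Q_j^\top X_j\|+\|Q_j^\top Y_j\| .
$$
The defects $d_j$ do not mention $Q_j^\top X_j$, so we bound this term first.

**Lemma B.1.** $\sum_{j=1}^kD_j\le5\eta$.

*Proof.* We have $X_1=0$. For $j\ge2$, let $G=Q_j^\top Q_{j-1}$ and put
$$
N=Q_j^\top X_j=G\beta_{j-1}^\top,\qquad Z=\beta_{j-1}^\top G,\qquad K=N-N^\top .
$$
Since $Z^\top=Q_{j-1}^\top Y_{j-1}$, we have $\|Z\|_F\le d_{j-1}$. By (1),
$$
Q_j^\top AQ_j-\alpha_j=N+Q_j^\top Y_j+Q_j^\top F_j .
$$
The left side is symmetric, so $\|K\|_F\le2d_j$.

Take a singular value decomposition $\beta_{j-1}=U\Sigma V^\top$, and let $G'=U^\top GV$. Then
$$
N'=U^\top NU=G'\Sigma,\qquad Z'=V^\top ZV=\Sigma G',\qquad K'=U^\top KU=N'-N'^\top .
$$
If $\sigma_s\le\sigma_r$, then $|N'_{rs}|\le|Z'_{rs}|$. Otherwise,
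$$
|N'_{rs}|\le|N'_{sr}|+|K'_{rs}|\le|Z'_{sr}|+|K'_{rs}| .
$$
Thus $\|N\|_F\le2\|Z\|_F+\|K\|_F\le2d_{j-1}+2d_j$. It follows that $D_j\le3d_j+2d_{j-1}$, and we sum over $j$. ∎

**An orthonormal system.** For $|z|=1$, define
$$
B_j=I+(z-1)Q_jQ_j^\top,\qquad \Pi_j=B_1\cdots B_{j-1},\qquad \Phi_j=\Pi_jQ_j ,
$$
with $\Pi_1=I$ and $\Phi_0=0$. The matrices $B_j$ and $\Pi_j$ are unitary, and $B_jQ_j=zQ_j$.

For $j\le k+1$, $\Phi_j$ is a polynomial in $z$ of degree at most $k$ with real coefficients. Let $\hat Q_j\in\mathbb R^{(k+1)n\times\ell}$ be the stack of these coefficients. Then $\hat Q_1=e_1\otimes Q_1$, and the block sum of $\hat Q_j$ is $\Phi_j(1)=Q_j$.

By Parseval's identity, inner products of stacks are averages over the unit circle. Multiplying a polynomial by $A$ corresponds to multiplying its stack by $\mathbf A=I_{k+1}\otimes A$.

We have $\Phi_j^*\Phi_j=I$. For $i<j$,
$$
\Phi_i^*\Phi_j=Q_i^\top B_i\cdots B_{j-1}Q_j=z\,Q_i^\top B_{i+1}\cdots B_{j-1}Q_j .
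$$
This polynomial has no constant term, so its average is zero. Hence the columns of $\hat Q_1,\dots,\hat Q_{k+1}$ are jointly orthonormal.

**The Lax pair.** For $1\le j\le k+1$, define the Hermitian matrices
$$
L_j=A+(\bar z-1)X_jQ_j^\top+(z-1)Q_jX_j^\top .
$$
Then $L_1=A$. Since $X_{j+1}Q_{j+1}^\top=Q_jY_j^\top$, we also have
$$
L_{j+1}=A+(z-1)Y_jQ_j^\top+(\bar z-1)Q_jY_j^\top .
$$

**Lemma B.2.** *For $1\le j\le k$ and $|z|=1$, the matrix $\mathcal E_j=B_j^*L_jB_j-L_{j+1}$ satisfies $\|\mathcal E_j\|\le4D_j$.*

*Proof.* Drop the index from $Q_j,X_j,Y_j,F_j$, and let $J=I-QQ^\top$. We compute the blocks of the Hermitian matrix $\mathcal E_j$ with respect to the range of $Q$ and its complement.

First, $J\mathcal E_jJ=JAJ-JAJ=0$. Second, by (1),
$$
\begin{aligned}
J\mathcal E_jQ&=zJ\big(AQ+(\bar z-1)X\big)-J\big(AQ+(z-1)Y\big)\\
&=(z-1)J(AQ-X-Y)=(z-1)JF .
\end{aligned}
$$
Third,
$$
Q^\top\mathcal E_jQ=(\bar z-1)Q^\top X+(z-1)X^\top Q-(z-1)Q^\top Y-(\bar z-1)Y^\top Q .
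$$
Since $|z-1|\le2$, we get $\|\mathcal E_j\|\le2\|F\|+4\|Q^\top X\|+4\|Q^\top Y\|\le4D_j$. ∎

Put $H_i=\Pi_{i+1}\mathcal E_i\Pi_{i+1}^*$. Then $\|H_i\|\le4D_i$ and
$$
H_i=\Pi_iL_i\Pi_i^*-\Pi_{i+1}L_{i+1}\Pi_{i+1}^* .
$$
Telescoping from $L_1=A$ gives
$$
A=\Pi_jL_j\Pi_j^*+\sum_{i<j}H_i. \tag{2}
$$

**The residual of the new recurrence.** For $1\le j\le k$, let
$$
W_j=A\Phi_j-\Phi_{j-1}\beta_{j-1}^\top-\Phi_j\alpha_j-\Phi_{j+1}\beta_j .
$$
This is a real polynomial of degree at most $k$. By (1),
$$
L_jQ_j=\bar zX_j+Q_j\alpha_j+Y_j+F_j+(z-1)Q_jX_j^\top Q_j .
$$
The definitions of $B_{j-1}$ and $B_j$ give
$$
\bar z\,\Pi_jX_j=\Phi_{j-1}\beta_{j-1}^\top,\qquad \Pi_jY_j=\Phi_{j+1}\beta_j-(z-1)\Phi_jQ_j^\top Y_j .
$$
Multiplying (2) on the right by $\Phi_j$ and using these three identities, we find
$$
W_j=N_j+\sum_{i<j}H_i\Phi_j,\qquad N_j=\Pi_jF_j+(z-1)\Phi_j\big(X_j^\top Q_j-Q_j^\top Y_j\big).
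$$
Here $\|N_j\|\le2D_j$ on the circle.

Let $x=(x_1,\dots,x_k)\in\mathbb R^{k\ell}$ be a unit vector. Exchanging the order of summation gives
$$
\sum_jW_jx_j=\sum_jN_jx_j+\sum_iH_i\Big(\sum_{j>i}\Phi_jx_j\Big).
$$
By orthonormality, each inner sum has $L^2$ norm at most $1$ on the circle. Therefore
$$
\Big\|\sum_jW_jx_j\Big\|_{L^2}\le2\sum_jD_j+4\sum_iD_i\le30\eta .
$$
If $W$ is the matrix whose block columns are the stacks of $W_1,\dots,W_k$, this says that $\|W\|\le30\eta$.

**The backward error.** Let $\hat Q=[\hat Q_1,\dots,\hat Q_k]$. By orthonormality, $\hat Q^\top W=\hat Q^\top\mathbf A\hat Q-T_k$, which is symmetric. Hence
$$
E=-W\hat Q^\top-\hat QW^\top(I-\hat Q\hat Q^\top)
$$
is symmetric and satisfies $E\hat Q=-W$. So the $\hat Q_j$ form an exact run for $\mathbf A+E$. Finally, for every $v$,
$$
\|Ev\|\le\|W\|\big(\|\hat Q^\top v\|+\|(I-\hat Q\hat Q^\top)v\|\big)\le\sqrt2\,\|W\|\,\|v\| .
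$$
Thus $\|E\|\le30\sqrt2\,\eta\le45\eta$. ∎

### Proof of Theorem 4.2

Lemma 3.1 and Theorem 4.1 give
$$
\|E\|\le Ck\varepsilon(\|A\|+\beta_{\max}).
$$
In the exact run, $\beta_j=\hat q_{j+1}^\top\tilde A\hat q_j$, so $\beta_{\max}\le\|A\|+\|E\|$. If $Ck\varepsilon\le1/3$, these two inequalities give $\beta_{\max}\le2\|A\|$. Hence $\|E\|\le\delta$. Since all $\beta_j>0$, the exact run is the output of the exact Lanczos process.

Part 1 follows from $T_k=\hat Q^\top\tilde A\hat Q$. For part 2, the vector $\hat Qy$ has unit norm and $\|(\tilde A-\theta I)\hat Qy\|=\beta_k|y_k|$. Weyl's inequality then gives the claim.

For part 3, recall that the zeros of $\pi_k$ are simple. Suppose that two of them, $\theta_1$ and $\theta_2$, lie in the interval. Then $(\lambda-\theta_1)(\lambda-\theta_2)>0$ on the support of $\tilde\mu=\mu_{\tilde A,\hat q_1}$. The polynomial
$$
g=\frac{\pi_k}{(\lambda-\theta_1)(\lambda-\theta_2)}
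$$
is a nonzero combination of the orthonormal polynomials $\pi_0,\dots,\pi_{k-2}$. Therefore
$$
0=\int\pi_kg\,d\tilde\mu=\int(\lambda-\theta_1)(\lambda-\theta_2)\,g^2\,d\tilde\mu>0,
$$
a contradiction. ∎

### Proof of Theorem 4.3

Let $q_1=e_1$, $q_2=e_2$ and $q_{j+2}=-q_j$. Then $Aq_j=(-1)^{j+1}q_{j+1}$. Let the computed product be
$$
Aq_j+\varepsilon q_{j+1}=(1\pm\varepsilon)Aq_j,
$$
and let all other operations be exact.

By induction, Algorithm 1 generates these vectors, with $\alpha_j=0$ and
$$
\beta_j=\beta_{j-1}+(-1)^{j+1}+\varepsilon .
$$
Thus $\beta_j=1+j\varepsilon$ for odd $j$, and $\beta_j=j\varepsilon$ for even $j$.

Let $j$ be the largest odd integer below $k$. The matrix $T_k$ has the principal submatrix $\begin{pmatrix}0&\beta_j\\\beta_j&0\end{pmatrix}$, so
$$
\lambda_{\max}(T_k)\ge\beta_j\ge1+(k-2)\varepsilon .
$$
For every model, $T_k$ is a compression of $\tilde A$, so $\lambda_{\max}(\tilde A)\ge\lambda_{\max}(T_k)$. Since $\operatorname{spec}A=\{-1,1\}$, the claim follows. ∎

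### Proof of Theorem 4.4

By homogeneity, assume $\|A\|=1$. Apply Theorem 4.1 to the run of Lemma 3.2. As in the proof of Theorem 4.2, we get $\beta_{\max}\le2$ and $\|E\|\le Ck\kappa\varepsilon\le1$.

Each factor $B_j$ is block diagonal for the splitting $\mathbb R^n\oplus\mathbb R^n$. After reordering coordinates, the vectors of the exact run therefore have the forms $(\hat v_j,0)$ and $(0,\hat w_j)$.

Let $\tilde S$ be the lower left block of the model. Its upper right block is $\tilde S^\top$, and $\|\tilde S-I_{2k+1}\otimes S\|\le\|E\|$. For $0\le j<k$, with $a_{-1}'=0$, the exact recurrence gives
$$
\tilde S\hat v_j=a_j\hat w_j+a_{j-1}'\hat w_{j-1},\qquad \tilde S^\top\hat w_j=a_j\hat v_j+a_j'\hat v_{j+1}. \tag{3}
$$
Put $\tilde A=\tilde S^\top\tilde S$. It is positive semidefinite, and
$$
\|\tilde A-I_{2k+1}\otimes A\|\le2\|E\|+\|E\|^2\le\delta .
$$

Define
$$
\tilde r_j=(-1)^j\|r_j\|\hat v_j,\qquad \tilde p_0=\tilde r_0,\qquad \tilde p_j=\tilde r_j+\frac{\|r_j\|^2}{\|r_{j-1}\|^2}\,\tilde p_{j-1}.
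$$
Then $\tilde r_0=e_1\otimes b$ and $\|\tilde r_j\|=\|r_j\|$, and the block sum of $\tilde r_j$ is $r_j$.

The first identity in (3) gives, by induction,
$$
\tilde S\tilde p_j=(-1)^ja_j\|r_j\|\hat w_j .
$$
Hence the exact step size $\|\tilde r_j\|^2/(\tilde p_j^\top\tilde A\tilde p_j)$ equals $a_j^{-2}$. The second identity in (3) gives
$$
\tilde r_j-a_j^{-2}\tilde A\tilde p_j=(-1)^{j+1}\|r_j\|\frac{a_j'}{a_j}\hat v_{j+1}=\tilde r_{j+1}.
$$
These are the exact CG recurrences. ∎

### Proof of Theorem 4.5

Let $\tilde\mu=\mu_{\tilde A,\,e_1\otimes b}$. By Theorem 4.4 and Proposition 2.3,
$$
h_k\le\int P^2\,d\tilde\mu
$$
whenever $\deg P\le k$ and $P(0)=1$. The measure $\tilde\mu$ has mass $\|b\|^2$ and is supported within $\delta$ of $\operatorname{spec}A$. This proves (a).

For (b), we may take $\delta=Ck\kappa\varepsilon\le1$, so that $\operatorname{spec}\tilde A\subset[0,2]$. Put $\mathbf A=I_{2k+1}\otimes A$ and $\nu=\mu_{A,x^\star}$.

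**The tail of the effective distribution.** We use the argument of Davis and Kahan (1970). Fix $t>0$. Let $X$ be the spectral projector of $\tilde A$ for $[0,t]$, and let $V$ be the spectral subspace of $\mathbf A$ for $(2t,\infty)$. Let $N$ be the norm of $X\mathbf A$ restricted to $V$. For a unit vector $y\in V$,
$$
\|X\mathbf Ay\|\le\|X\tilde Ay\|+\delta\le t\,\|X\mathbf A(\mathbf A^{-1}y)\|+\delta\le\frac N2+\delta .
$$
Thus $N\le2\delta$. Splitting $e_1\otimes x^\star$ into its components in $V^\perp$ and $V$ gives
$$
\tilde\mu([0,t])=\|X\mathbf A(e_1\otimes x^\star)\|^2\le8t^2\,\nu([0,2t])+8\delta^2\|x^\star\|^2. \tag{4}
$$

**A polynomial concentrated at the edge.** Let $s=\lceil\xi\rceil+4$ and $m=\lfloor k/s\rfloor$. For $\lambda=2\sin^2\phi$, put
$$
P(\lambda)=\left(\frac{\sin((2m+1)\phi)}{(2m+1)\sin\phi}\right)^{s}.
$$
This is a polynomial of degree $ms\le k$ with $P(0)=1$. Since $2m+1\ge k/s$, on $[0,2]$ we have
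$$
P(\lambda)^2\le\min\{1,(t_0/\lambda)^s\},\qquad t_0=\frac{2s^2}{k^2}.
$$
By Fubini's theorem,
$$
h_k\le\int_{t_0}^\infty\tilde\mu([0,t])\,s\,t_0^s\,t^{-s-1}\,dt .
$$
Insert (4) and take expectations. Using $\mathbb E\|x^\star\|^2=\mathbb E\,\nu([0,1])\le R^2$ and $s>\xi+3$, we obtain
$$
\mathbb E\,h_k\le R^2\left(\frac{2s}{s-\xi-3}\,(2t_0)^{\xi+3}+8\delta^2\right).
$$
Substituting the values of $t_0$ and $\delta$ proves (b). ∎
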